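\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\G}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cA}{\mathcal A}
\newcommand{\cU}{\mathcal U}
\newcommand{\sP}{\mathsf P}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\lau}{(\!(\varpi)\!)}
\newcommand{\pow}{[\![\varpi]\!]}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ddim}{ddim}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Spec}{Spec}

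\title{Kac-Moody groups, LS paths and Mirkovi\'c-Vilonen bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a split Kac-Moody group, symmetrizable or not, over $k\lau$, where $k$ is algebraically closed of any characteristic. We show that a spherical orbit and a negative semi-infinite orbit of the affine grassmannian of $G$ meet in a variety of pure dimension. Its irreducible components are exactly the closures of the sets of segments of the hovel which retract onto an LS path, as Gaussent and Rousseau expected. We then let the Langlands dual algebra act on these components by intersection multiplicities, and we prove that they form a perfect basis of the dual Weyl module over $\Z$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a split Kac-Moody group and $\mathfrak g^\vee$ its Langlands dual algebra. Let $k$ be an algebraically closed field and $K=k\lau$. For a dominant coweight $\lambda$ and a coweight $\nu$, we consider in the affine grassmannian $\G$ of $G$ the intersection $\G_{\lambda,\nu}$ of the spherical orbit of $\varpi^\lambda$ with the $U^-(K)$-orbit of $\varpi^\nu$. When $G$ is reductive, I.~Mirkovi\'c and K.~Vilonen \cite{MV} proved that $\G_{\lambda,\nu}$ has pure dimension $\hgt(\lambda-\nu)$, the height of $\lambda-\nu$. They also proved that the irreducible components of these varieties, the MV cycles, form a basis of the dual Weyl module $\nabla(\lambda)$ over $\Z$. S.~Gaussent and P.~Littelmann \cite{GL} parametrized the cycles by LS galleries, and P.~Baumann and S.~Gaussent \cite{BaG} showed that this parametrization respects crystals. The action of the Chevalley generators was expressed through intersection multiplicities by P.~Baumann, J.~Kamnitzer and A.~Knutson \cite{BKK}.

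For $G$ symmetrizable and $k=\mathbb C$, S.~Gaussent and G.~Rousseau \cite{GR} identified $\G_{\lambda,\nu}$ with a set of segments in their hovel. Sorting the segments by their retractions cuts this set into finitely many pieces $S(\pi)$, indexed by Hecke paths. Their main theorem parametrizes $S(\pi)$ by an open subset of $\mathbb C^N$, where $N=\ddim\pi$ is at most $\hgt(\lambda-\nu)$, with equality exactly for LS paths. They expected that the closures of the LS pieces are the MV cycles, and that the parameters give open subvarieties of these cycles \cite[6.3]{GR}.

The closest later work is that of A.~Bouthier and E.~Vasserot \cite{BV}. For $G$ symmetrizable, and with polynomial loops, they show that $\G_{\lambda,\nu}$ is a scheme of finite type and of dimension $\hgt(\lambda-\nu)$, and that the number of its components \emph{of that dimension} is a weight multiplicity. They obtain these two numbers by counting points, which leaves room for smaller components. For affine $G$ they deduce a geometric Satake equivalence, by matching the simple objects of two semisimple categories.

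Here we extend both theorems of Mirkovi\'c and Vilonen to every Kac-Moody matrix and every characteristic. As in \cite{BV}, the group $G$ is taken simply connected. The algebraic structure is the one inherited from $U^-(K)$, as proposed in \cite{GR}.

\begin{theo}[see \ref{co:varieties}, \ref{pr:strata}, \ref{th:pure} and \ref{th:LS}]\label{theoA}
The set $\G_{\lambda,\nu}$ is a quasi-affine variety, empty or of pure dimension $\hgt(\lambda-\nu)$. For each Hecke path $\pi$ of shape $\lambda$ from $-\nu$ to $0$, the subset $S(\pi)$ is locally closed, and its parameters define an isomorphism onto a nonempty open subvariety of $k^{\ddim\pi}$. The map $\pi\mapsto\overline{S(\pi)}$ is a bijection from the LS paths onto the set of all irreducible components of $\G_{\lambda,\nu}$.
\end{theo}

Let $\cV(\lambda)$ be the free abelian group on the components of all the $\G_{\lambda,\nu}$. For each simple root $\alpha_i$, a natural Cartier divisor cuts out $\G_{\lambda,\nu+\alpha_i^\vee}$ on the closure of a component of $\G_{\lambda,\nu}$. Intersection with this divisor defines an operator $E_i$ on $\cV(\lambda)$.

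\begin{theo}[see \ref{th:LS}, \ref{pr:perfect}, \ref{pr:divided} and \ref{th:module}]\label{theoB}
The operators $E_i$ and the grading by $\nu$ extend uniquely to an action of $\mathfrak g^\vee$ on $\cV(\lambda)\otimes\mathbb Q$, and $\cV(\lambda)$ is the dual Weyl module $\nabla(\lambda)$ over $\Z$. The MV cycles form a perfect basis, whose crystal is Littelmann's crystal of LS paths. The matrices of the $E_i^m/m!$ in this basis have nonnegative integer entries.
\end{theo}

A geometric action of this kind was conjectured for Coulomb branches by A.~Braverman, M.~Finkelberg and H.~Nakajima \cite{BFN}, and was constructed by Nakajima in affine type $A$ \cite{Nak}. We do not compare our varieties with Coulomb branches, and we construct no category of sheaves. The proof of Theorem~\ref{theoB} goes through the intersections of opposite semi-infinite orbits $\cS^\pm_\mu$.

\begin{theo}[see \ref{co:stable} and \ref{th:module}]\label{theoC}
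The variety $\cS^+_0\cap\cS^-_{-\gamma}$ is empty or of pure dimension $\hgt\gamma$. As $\gamma$ varies, its components form a $\Z$-basis of the graded dual of the Kostant form of $U(\mathfrak n^\vee)$. This basis is perfect for the transposes of both left and right multiplications.
\end{theo}

These varieties are the counterparts in $\G$ of the central fibres of A.~Braverman, M.~Finkelberg and D.~Gaitsgory \cite{BFG}. Those authors conjectured the purity for all Kac-Moody algebras; in finite and affine types they proved it and obtained the crystal $B(\infty)$.

Several ideas below are borrowed. The reduction to rank one is that of Braverman and Gaitsgory \cite{BrG}, and bounding dimensions by successive hypersurface sections comes from \cite{MV}. The finiteness argument of~\ref{ss:sign} adapts those of \cite{BFG} and \cite{BV}, and Lemma~\ref{le:Hebert} is due to A.~H\'ebert \cite{Heb}. Our definition of $E_i$ is modelled on a theorem of \cite{BKK}. The last step of~\ref{ss:Serre} imitates the proof of the Serre relations for characters of quiver Hecke algebras \cite{KL}.

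Section~\ref{se:recall} collects what we need on groups, hovels and paths. The varieties are constructed in Section~\ref{se:alg}. In Section~\ref{se:MV} we project segments to a tree and prove Theorem~\ref{theoA}. Section~\ref{se:action} is devoted to the operators $E_i$ and to Theorems~\ref{theoB} and~\ref{theoC}.

\section{Kac-Moody groups and the hovel}\label{se:recall}

This section fixes notation and lists the known results that we use. The hovel of \cite{GR} was constructed for all split Kac-Moody groups and all valued fields in \cite{Rou}; see also \cite{Heb26}. We write $\cO=k\pow$, and $\omega$ for the valuation of $K$. A variety is a reduced separated $k$-scheme of finite type, identified with its set of $k$-points.

\subsection{Kac-Moody groups}

Fix a Kac-Moody matrix indexed by a finite set $I$, dual lattices $X$ and $Y$, linearly independent simple roots $\alpha_i\in X$, and simple coroots $\alpha_i^\vee\in Y$. Simple connectedness means that there are $\Lambda_i\in X$ with $\Lambda_i(\alpha_j^\vee)=\delta_{ij}$. Put $\hgt=\sum_i\Lambda_i$ and $Q^\vee_+=\sum_i\mathbb N\alpha_i^\vee$. Let $W$ be the vectorial Weyl group, $\Phi^+$ the set of positive real roots, and $X^+$, $Y^+$ the sets of dominant elements.

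The algebras $\mathfrak g$ and $\mathfrak g^\vee$ are defined over $\mathbb Q$ by the Serre presentation, and $\cU$, $\cU^\vee$ are the Kostant forms of their enveloping algebras. For $\lambda\in Y^+$, let $L^{\max}(\lambda)$ be the largest integrable quotient of the Verma module of $\mathfrak g^\vee$, with generator $v_\lambda$. It is irreducible in the symmetrizable case. The \emph{dual Weyl module} $\nabla(\lambda)$ is the contragredient of $\cU^\vee v_\lambda\subset L^{\max}(\lambda)$. In the same way, for $\Lambda\in X^+$, we have the Weyl modules $V_{\pm\Lambda}=\cU v_{\pm\Lambda}\otimes k$, of highest weight $\Lambda$ and of lowest weight $-\Lambda$. We set $\hat V_{\pm\Lambda}(K)=\prod_\chi(V_{\pm\Lambda})_\chi\otimes K$, and we call a vector \emph{integral} if its coordinates are in $\cO$.

The minimal group $G(K)$ has the usual subgroups $T(K)$, $N(K)$, $U^\pm(K)$ and root homomorphisms $x_\alpha$. We choose lifts $\dot w\in N(k)$ of the elements of $W$. The Chevalley involution $\tau$ inverts $T$ and exchanges $U^+$ and $U^-$. The following facts are in \cite[\S3]{Rou} and \cite[Ch.~8]{Mar}.

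\smallskip
1) There are pro-unipotent $k$-groups $\hat U^\pm$, whose algebras of functions are the graded duals of $\cU^\pm\otimes k$. Each closed set $\Psi$ of roots of one sign defines a closed subgroup $\hat U_\Psi$. Its elements are, in a unique way, ordered products of twisted exponentials, one for each vector of a basis of $\bigoplus_{\alpha\in\Psi}\mathfrak g_\alpha$. Finitely many prescribed factors may be put first. The arguments of the factors are the \emph{coordinates} of the element.

2) For $J\subset I$ with $|J|\le1$, let $L_J$ be the standard Levi subgroup. It is $T$, or it has derived group $SL_2$. Let $\hat U_J^\pm$ be the subgroup of $\hat U^\pm$ defined by the roots other than $\pm\alpha_j$, $j\in J$. We have the groups $\hat P_J^\pm=\hat U_J^\pm\rtimes L_J$ and $P_J^\pm(K)=\hat P_J^\pm(K)\cap G(K)$. We write $B^\pm$ for $P^\pm_\emptyset$.

3) Mathieu's negative completion $\hat G$ contains $G(K)$ and $\hat U^-(K)$, which meet in $U^-(K)$. It has the Birkhoff decomposition $\hat G=U^+(K)N(K)\hat U^-(K)$. It acts on $V_{-\Lambda}\otimes K$ and on the graded dual of $V_\Lambda\otimes K$, hence on $\hat V_\Lambda(K)$. On $\hat P_J^-$, these actions come from algebraic representations.

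\smallskip
Everything has a mirror image under $\tau$. Let $X_J^+$ be the set of $\Lambda\in X^+$ that vanish on $\alpha_j^\vee$ for $j\in J$.

\begin{lemm}\label{le:coeff}
The coordinates of the vectors $uv_\Lambda$, for $\Lambda\in X_J^+$, span $k[\hat U_J^-]$. The matrix coefficients of $p^{\pm1}$ in the $V_\Lambda$, for $\Lambda\in X^+$, generate $k[\hat P_J^-]$.
\end{lemm}

\begin{proof}
In any given degree, the Weyl module coincides with the generalized Verma module as soon as the $\Lambda(\alpha_i^\vee)$, $i\notin J$, are large. The latter module is free of rank one over the graded dual of $k[\hat U_J^-]$. This gives the first assertion.

Write $p=u\ell$. The top $L_J$-layers of the $V_\Lambda$ include the characters in $X_J^+$ and, if $J=\{j\}$, the plane of highest weight $\Lambda_j$. They give a closed embedding of $L_J$, so we recover $\ell$. We then recover $u$ from $uv_\Lambda=\Lambda(\ell)^{-1}pv_\Lambda$, for $\Lambda\in X^+_J$.
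\end{proof}

\subsection{The hovel and the affine grassmannian}

The group $G(K)$ acts on the hovel $\mathcal I$, which is the union of the translates of $\A=Y\otimes\R$. The element $\varpi^\mu$ translates $\A$ by $-\mu$. For $z\in\A$, let $U_z^\pm$ be the group of elements of $U^\pm(K)$ whose coordinates at each root $\alpha$ have valuation at least $-\alpha(z)$. By \cite[\S\S4--5]{Rou}, the fixator of $z$ satisfies
\begin{equation}\label{eq:fix}
G_z=U_z^+U_z^-N_z=U_z^-U_z^+N_z,\qquad G_z\cap U^\pm(K)=U_z^\pm,
\end{equation}
where $N_z$ is the fixator of $z$ in $N(K)$. Moreover $gz\in\A$ if and only if $g\in N(K)G_z$.

Each orbit $U^-(K)y$ meets $\A$ in a single point $\rho(y)$. A \emph{segment of shape} $\lambda\in Y^+$ is a map $\sigma:t\mapsto g(z+t\lambda)$ on $[0,1]$. It is determined by its two ends. One can subdivide $[0,1]$ so that, on each piece, $\rho\sigma$ is affine and $\sigma=u\,\rho\sigma$ for some $u\in U^-(K)$.

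We identify $\G=G(K)/G_0$ with the orbit of $0$ in $\mathcal I$, and we set
\[
\cS^\pm_\mu=U^\pm(K)\varpi^\mu G_0/G_0,\qquad \G_\lambda=G_0\varpi^\lambda G_0/G_0,\qquad \G_{\lambda,\nu}=\G_\lambda\cap\cS^-_\nu .
\]
For each sign, the $\cS_\mu^\pm$ form a partition of $\G$. For $\mathbf a\subset Y$, let $\cS^\pm_{\mathbf a}$ be the union of the $\cS^\pm_\mu$, $\mu\in\mathbf a$. We have
\begin{equation}\label{eq:cover}
\G_\lambda\subset\bigcup_{w\in W}\dot w\cS^+_\lambda,\qquad \G_\lambda\cap\cS_\lambda^+=U_0^+\varpi^\lambda G_0/G_0 .
\end{equation}
Indeed $G_0=N_0U_0^+U_0^-$, and $U_0^-$ fixes $-\lambda$. Next, if $u\in U^+(K)$ and $u\varpi^\lambda\in G_0\varpi^\lambda G_0$, then $uv_{-\Lambda}=\varpi^{\Lambda(\lambda)}u\varpi^\lambda v_{-\Lambda}$ is integral for all $\Lambda$. So $u\in U_0^+$ by Lemma~\ref{le:coeff}.

\subsection{Hecke paths and LS paths}\label{ss:paths}

A \emph{Hecke path} of shape $\lambda$ is a piecewise affine path $\pi:[0,1]\to\A$, with derivative in $W\lambda$, subject to the following condition. At each time $t$, one passes from $\pi'_-(t)$ to $\pi'_+(t)$ by steps $\xi\mapsto r_\beta\xi$, where $\beta\in\Phi^+$, $\beta(\xi)<0$ and $\beta(\pi(t))\in\Z$. In particular, once the derivative equals $\lambda$, it remains so.

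Let $0<t_1<\dots<t_m\le1$ be the times at which the set
\[
\{\beta\in\Phi^+\mid \beta(\pi(t))\in\Z,\ \beta(\pi'_-(t))<0\}
\]
is nonempty, and call $\Psi_l$ this finite set at time $t_l$. The \emph{dual dimension} is $\ddim\pi=\sum_l|\Psi_l|$. We put $t_0=0$ and $t_{m+1}=1$.

For $x=g(-\lambda)\in\G_\lambda$, with $g\in G_0$, put $\sigma_x(t)=g((t-1)\lambda)$ and $\pi_x=\rho\sigma_x$. Let $S(\pi)=\{x\in\G_\lambda\mid\pi_x=\pi\}$. We use the following results.

\begin{itemize}
\item[(H1)] The retraction of a segment of shape $\lambda$ is a Hecke path of shape $\lambda$ (\cite[Th.~6.2]{GR}; \cite{Heb26} in general).
\item[(H2)] There are finitely many Hecke paths of shape $\lambda$ from $-\nu$ to $0$. They satisfy $\ddim\pi\le\hgt(\lambda-\nu)$, with equality if and only if $\pi$ is an LS path \cite[Prop.~5.8, Cor.~5.9]{GR}. That part of \cite{GR} does not assume symmetrizability.
\item[(H3)] The LS paths of shape $\lambda$ ending at $0$ are the paths obtained from the straight one by the root operators $f_i$ \cite{Lit94}. The local minima of $\alpha_i\pi$ are integers \cite[4.5]{Lit95}, so $f_i$ has the following description. Let $b=\min\alpha_i\pi$, and let $t'$ be the last time at which $b$ is attained. Then $f_i\pi$ is defined if and only if $b<0$. In that case $f_i\pi=\pi+\chi\alpha_i^\vee$, where $\chi=1$ on $[0,t']$ and $\chi=\max(0,b+1-\alpha_i\pi)$ on $[t',1]$.
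\item[(H4)] The number of LS paths of shape $\lambda$ from $-\nu$ to $0$ is $\dim L^{\max}(\lambda)_\nu$ \cite{Lit94}. Without symmetrizability, both numbers are given by the Weyl-Kac formula, by \cite{JL} and \cite[\S8.3]{Kum} respectively.
\end{itemize}

Thus $\G_{\lambda,\nu}$ is a finite disjoint union of sets $S(\pi)$. If it is nonempty, $\nu$ lies in the convex hull of $W\lambda$. Hence $\lambda-\nu\in Q_+^\vee$, and each coset of $\Z\alpha_i^\vee$ contains finitely many such $\nu$.

For $a=(a_{l,\beta})\in k^{\ddim\pi}$, put $u_l(a)=\prod_{\beta\in\Psi_l}x_{-\beta}(a_{l,\beta}\varpi^{\beta(\pi(t_l))})$, the factors being ordered as in \cite[6.3]{GR}. The next lemma is taken from there; we recall the argument.

\begin{lemm}\label{le:param}
Let $\sigma$ be a segment with $\sigma(1)\in\A$, and let $\pi=\rho\sigma$. There is $a\in k^{\ddim\pi}$ such that
\begin{equation}\label{eq:param}
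\sigma(t)=u_m(a)\cdots u_l(a)\,\pi(t)\qquad\text{for } t_{l-1}\le t\le t_l,\quad 1\le l\le m+1.
\end{equation}
\end{lemm}

\begin{proof}
Take a subdivision as above which contains the $t_l$, and work backwards from $1$. Let $[t',t]$ be a piece, on which $\sigma=u\pi$, and let $u'$ be the product found so far. Then $u'^{-1}u\in U^-_z$, where $z=\pi(t)$. If $t=t_l$, reduction modulo $\varpi$ at $z$ lets us write $u'^{-1}u=u_l(a)u''$, where the coordinates of $u''\in U^-_z$ at $-\beta$, for $\beta\in\Psi_l$, have valuation greater than $\beta(z)$. Otherwise, put $u''=u'^{-1}u$. A positive root which decreases along $\pi$ on $[t',t]$ is real, and it takes no integer value on $]t',t[$. So $u''$ fixes $\pi([t',t])$.
\end{proof}

The proof of \cite[Th.~6.3]{GR} shows that \eqref{eq:param} defines a segment as soon as each successive parameter avoids at most one value. It takes place in the twin buildings at the points $\pi(t_l)$, and it applies to the hovels of \cite{Rou}; compare \cite[\S4]{GR14}. So:
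\begin{itemize}
\item[(H5)] The set of $a$ for which \eqref{eq:param} defines a segment is Zariski dense.
\end{itemize}
We need (H5) only for the Hecke paths that are not LS.

\begin{lemm}[\cite{Heb}]\label{le:Hebert}
The set $\cS^+_\mu\cap\cS^-_{\mu-\gamma}$ is empty unless $\gamma\in Q^\vee_+$. If $\xi\in Y^+$ is regular, $n\ge\hgt\gamma$ and $\lambda=n\xi$, then $\cS^+_\lambda\cap\cS^-_{\lambda-\gamma}\subset\G_\lambda$.
\end{lemm}

\begin{proof}
By translation we may assume $\mu=\lambda$. Let $u(-\lambda)$, with $u\in U^+(K)$, be a point of the intersection. Put $\sigma(t)=u(-\lambda+t\xi)$ for $0\le t\le n'$, where the integer $n'>n$ is so large that $u$ fixes $-\lambda+n'\xi$. Up to parametrization, $\pi=\rho\sigma$ is a Hecke path, and $\gamma=\int_0^{n'}(\xi-\pi')\,dt$. So $\gamma\in Q^\vee_+$.

We have $\hgt(\xi-w\xi)\ge1$ for $w\ne1$. So the times at which $\pi'\neq\xi$ form an initial interval of length at most $\hgt\gamma$. Lemma~\ref{le:param} then gives $\sigma=\pi$ on $[n,n']$. Hence $\sigma(n)=0$, that is, $u\in G_0$.
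\end{proof}

\section{Algebraic structures}\label{se:alg}

Each of the groups $\hat P_J^\pm$ gives a notion of regular map to $\G$ (\ref{ss:regular}). We compare these notions in \ref{ss:sign}, and deduce in \ref{ss:varieties} that the sets we need are varieties. In \ref{ss:strata} we show that the parameters of Lemma~\ref{le:param} are algebraic coordinates.

\subsection{Regular maps}\label{ss:regular}

Let $\sQ=P^-_{J'}$, with $|J'|\le1$. Let $\hat G_0\subset\hat G$ be the stabilizer of the sets of integral vectors of all the $\hat V_\Lambda(K)$. It contains $G_0$, and it meets $\hat\sQ(K)$ in $\hat\sQ(\cO)$ by Lemma~\ref{le:coeff}. As $G(K)=B^-(K)G_0$, it meets $G(K)$ in $G_0$. Therefore
\[
\G\subset\hat\sQ(K)/\hat\sQ(\cO)\subset\hat G/\hat G_0 .
\]
We write $[p]$ for the class of $p\in\hat\sQ(K)$, and we call $p$ a \emph{lift} of $[p]$.

For $n\ge1$, consider the negative roots whose coefficients outside $J'$ have sum at most $-n$. They define a normal subgroup $\hat U_{[n]}$ of $\hat\sQ$, and $\sQ_n=\hat\sQ/\hat U_{[n]}$ is a linear algebraic group. Its affine grassmannian $\Gr_{\sQ_n}$ is a separated ind-scheme of ind-finite type \cite[\S1.2]{Zhu}. The group $\sQ_n$ is built by extensions from $\mathbb G_a$, $\mathbb G_m$ and $SL_2$, so morphisms to $\Gr_{\sQ_n}$ lift to the loop group locally in the Zariski topology. The maps $q_n:\hat\sQ(K)/\hat\sQ(\cO)\to\Gr_{\sQ_n}$, taken together, separate points.

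\begin{defi}
A map $f$ from a variety to $\G$ is \emph{$\sQ$-regular} if each point has an affine neighbourhood $\Spec R$ on which $f(s)=[p(s)]$ for some $p\in\hat\sQ(R\lau)$. A subset of $\G$ is \emph{bounded} if it lies in the image of a $\sQ$-regular map. A \emph{$\sQ$-variety} is a subset of $\G$ with a structure of variety for which the inclusion is $\sQ$-regular and some $q_n$ is an immersion.
\end{defi}

A map from a variety to a $\sQ$-variety is a morphism if and only if it is $\sQ$-regular. So the structure of a $\sQ$-variety is unique, and it passes to locally closed subsets. Regular maps for $P_J^+$ are defined by symmetry.

A $B^-$-regular map is $P_i^-$-regular. The converse holds for maps with values in a single $\cS^-_\nu$. To see this, let $v_-,v_+$ be a weight basis of the two-dimensional representation of $L_i$, with $v_-$ of lowest weight $-\Lambda_i$. If $p=u\ell$, the vector $\varpi^{-\Lambda_i(\nu)}\ell^{-1}v_-$ is unimodular in $R\pow^2$. It is then $gv_-$ for some $g\in SL_2(R\pow)$, and $pg\in\hat B^-(R\lau)$.

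\subsection{Changing the sign}\label{ss:sign}

Let $\sP=P_J^+$ with $|J|\le1$. Fix $\theta\in Y$ and a nonempty subset $\mathcal W\subset W$, and put $\Theta=\theta+\sum_{j\in J}\Z\alpha_j^\vee$. For $g\in\hat G$ and $\Lambda\in X_J^+$, set
\[
y_{w,\Lambda}(g)=\varpi^{\Lambda(\theta)}g^{-1}\dot w\,v_\Lambda\in\hat V_\Lambda(K).
\]
Let $\Omega$ be the set of points $[g]\in\bigcup_{w\in\mathcal W}\dot w\cS^+_\Theta$ such that $y_{w,\Lambda}(g)$ is integral for all $w\in\mathcal W$ and all $\Lambda\in X_J^+$. Two cases matter. If $\mathcal W=\{w\}$, then $\Omega=\dot w\cS^+_\Theta$. If $\mathcal W=W$, $J=\emptyset$ and $\theta=\lambda$, then $\Omega\supset\G_\lambda$ by \eqref{eq:cover}.

\begin{prop}\label{pr:sign}
1) Let $f$ be a $\sQ$-regular map with values in $\Omega$, and let $w\in\mathcal W$. Then $f^{-1}(\dot w\cS^+_\Theta)$ is open, and $\dot w^{-1}f$ is $\sP$-regular on it.

2) Each bounded subset of $\Omega$ lies in a $\sQ$-variety contained in $\Omega$.
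\end{prop}

The proof uses a lemma. For $c=(w,w')\in\mathcal W\times W$, let $\delta_{c,\Lambda}(g)$ be the coefficient of $v_\Lambda$ in $\dot w'y_{w,\Lambda}(g)$. Put $\Lambda_0=\sum_{i\notin J}\Lambda_i$ and $\delta_c=\delta_{c,\Lambda_0}$. If $p\in\sQ(K)$ lifts a point of $\dot w\cS^+_\Theta$, then $p\in\dot wU^+(K)\varpi^\mu U_0^-N_0$ with $\mu\in\Theta$, by \eqref{eq:fix}. So $\delta_{(w,w')}(p)\in\cO^*$ for some $w'$.

\begin{lemm}\label{le:chart}
Let $\Spec R$ be a variety and $p\in\hat\sQ(R\lau)$. Assume that all the $\delta_{c,\Lambda}(p)$ lie in $R\pow$, and that $\delta_c(p)$ is a unit of this ring. Then there are $p^+\in\hat\sP(R\lau)$ and $u^-\in\hat U_J^-(R\lau)$ such that, at each point $s$,
\[
p^+(s)\in\sP(K)\qquad\text{and}\qquad p(s)=\dot w\,p^+(s)\,u^-(s)\,\dot w'.
\]
All the $y_{w,\Lambda}(p(s))$ are integral if and only if $u^-(s)\in\hat U_J^-(\cO)$. In that case $[p(s)]=\dot wp^+(s)G_0\in\dot w\cS^+_\Theta$.
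\end{lemm}

\begin{proof}
As $\delta_c(p(s))\neq0$, the middle factor in the Birkhoff decomposition of $\dot w^{-1}p(s)\dot w'^{-1}$ fixes $\Lambda_0$, so it lies in $L_J(K)$. This gives the factorization at each point, and then
\[
\dot w'y_{w,\Lambda}(p)=\delta_{c,\Lambda}(p)\,(u^-)^{-1}v_\Lambda,\qquad \delta_{c,\Lambda}(p)=\varpi^{\Lambda(\theta)}\Lambda(p^+)^{-1}.
\]
Thus $\delta_{c,\Lambda}(p)$ is multiplicative in $\Lambda$. Since $n\Lambda_0-\Lambda\in X_J^+$ for large $n$, it is a unit of $R\pow$. Lemma~\ref{le:coeff} now shows that $u^-\in\hat U_J^-(R\lau)$, and it gives the last two assertions. Finally $p^+=\dot w^{-1}p\,\dot w'^{-1}(u^-)^{-1}$ acts on each $V_{-\Lambda}\otimes R\lau$. So $p^+\in\hat\sP(R\lau)$, by the mirror image of Lemma~\ref{le:coeff}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:sign}]
1) Let $f(s_0)\in\dot w\cS^+_\Theta$, and write $f=[p]$ near $s_0$. Multiplying $p$ by a constant element of $\hat\sQ(\cO)$, we may assume $p(s_0)\in\sQ(K)$. Then $\delta_c(p(s_0))\in\cO^*$ for some $c=(w,w')$. All the $\delta_{c,\Lambda}(p)$ are in $R\pow$, because $f$ has values in $\Omega$. So Lemma~\ref{le:chart} applies on a neighbourhood of $s_0$.

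2) Let $\Sigma\subset\Omega$ lie in the image of a $\sQ$-regular map $f$. The argument of 1) applies on the space $f^{-1}(\Sigma)$, which is quasi-compact. It gives a finite set $F\subset\mathcal W\times W$ such that each point of $\Sigma$ has a lift $p$ with $\delta_c(p)\in\cO^*$ for some $c\in F$. Choose $n$ such that $\dot w'\hat U_{[n]}\dot w'^{-1}\subset\hat U_J^-$ for all $(w,w')\in F$. For $c\in F$, the functions $\delta_{c,\Lambda}$ are then right invariant under $\hat U_{[n]}(K)$.

The closure $M$ of $q_n(\Sigma)$ is a variety. On a neighbourhood $\Spec R\subset M$ of a point $s_0\in q_n(\Sigma)$, lift the inclusion $M\subset\Gr_{\sQ_n}$ to some $p\in\hat\sQ(R\lau)$. After multiplying $p$ by a constant, we have $\delta_c(p(s_0))\in\cO^*$ for some $c\in F$. The $\delta_{c,\Lambda}(p)$ take values in $\cO$ on the dense set $q_n(\Sigma)$, so they lie in $R\pow$. We shrink the neighbourhood so that Lemma~\ref{le:chart} applies.

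By the product decomposition, $\hat U_J^-=C\times\dot w'\hat U_{[n]}\dot w'^{-1}$ as a scheme, where $C$ is an affine space. Multiplying $p$ by an element of $\hat U_{[n]}(R\lau)$, we arrange that $u^-\in C(R\lau)$. Suppose that $x\in\Sigma$ and that $s=q_n(x)$ is in $\Spec R$. Then $x=[p(s)u]$ with $u\in\hat U_{[n]}(K)$. By the lemma, $u^-(s)\,\dot w'u\dot w'^{-1}\in\hat U_J^-(\cO)$. So $u^-(s)\in C(\cO)$, $u\in\hat U_{[n]}(\cO)$ and $x=[p(s)]$.

By density, $u^-\in C(R\pow)$, and the vectors $y_{w'',\Lambda}(p(s))$ are integral for all $s$ and all $w''\in\mathcal W$. Hence $s\mapsto[p(s)]$ is a $\sQ$-regular local section of $q_n$, with values in $\Omega$. Two such sections agree on a dense set. They agree everywhere, because all the $\Gr_{\sQ_{n'}}$ are separated. So they glue to a section over an open subset of $M$, and its image is the required $\sQ$-variety.
\end{proof}

\subsection{The varieties}\label{ss:varieties}

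An \emph{$i$-string} is a set of the form $\{\nu,\nu+\alpha_i^\vee,\dots,\nu+m\alpha_i^\vee\}$.

\begin{coro}\label{co:varieties}
Let $\mathbf a$ be a $j$-string and $\mathbf b$ an $i$-string.

1) The sets $\G_\lambda\cap\cS^-_{\mathbf b}$ and $\cS^+_{\mathbf a}\cap\cS^-_{\mathbf b}$ are $P_i^-$-varieties. Substrings give locally closed subvarieties. If $\mathbf b$ is a point, the structure does not depend on $i$, and the varieties are quasi-affine.

2) The set $\G_\lambda\cap\cS^+_\lambda\cap\cS^-_{\mathbf b}$ is open in $\G_\lambda\cap\cS^-_{\mathbf b}$ and closed in $\cS^+_\lambda\cap\cS^-_{\mathbf b}$.

3) The translations $\varpi^\mu$ and the involution $\tau$ induce isomorphisms between the varieties $\cS^+_{\mathbf a}\cap\cS^-_{\mathbf b}$.
\end{coro}

\begin{proof}
The two sets are bounded, by (H2) and Lemmas~\ref{le:param} and~\ref{le:Hebert}. So each lies in a $\sQ$-variety $\Sigma'$ contained in the corresponding $\Omega$. Here $\sQ=P_i^-$; if $\mathbf b$ is a point, we may also take $\sQ=B^-$.

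We check that the two sets are locally closed in $\Sigma'$. The condition $x\in\cS^-_{\mathbf b}$ is a locally closed condition on the image of $x$ in the grassmannian of the Levi subgroup of $\sQ$. By Proposition~\ref{pr:sign}~1), the same holds for the condition $x\in\cS^+_{\mathbf a}$, with $\sP$ in place of $\sQ$. In the case of $\G_\lambda$, the open sets $\Sigma'\cap\dot w\cS^+_\lambda$ cover $\Sigma'$. On them we have locally $\dot w^{-1}x=[u\varpi^\lambda]$, with $u\in\hat U^+(R\lau)$. By \eqref{eq:cover}, $x\in\G_\lambda$ if and only if $u(x)\in\hat U^+(\cO)$, which is a closed condition. This also proves 2).

Independence of $i$ follows from the end of \ref{ss:regular}. The grassmannian of a unipotent group is an increasing union of affine spaces, whence the quasi-affineness. For 3), translations preserve regularity. The inclusion of $\cS^+_{\mathbf a}\cap\cS^-_{\mathbf b}$ is $P_j^+$-regular, so its composite with $\tau$ is $P_j^-$-regular. Thus $\tau$ is a morphism to $\cS^+_{-\mathbf b}\cap\cS^-_{-\mathbf a}$.
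\end{proof}

\subsection{Segments with a given retraction}\label{ss:strata}

\begin{prop}\label{pr:strata}
The set $S(\pi)$ is locally closed in $\G_{\lambda,\nu}$. For $x\in S(\pi)$, the parameter $a$ of $\sigma_x$ is unique, and $x\mapsto a$ is an immersion $S(\pi)\to k^{\ddim\pi}$. By {\rm (H5)}, its image is open and nonempty.
\end{prop}

\begin{proof}
We view the points of $\sigma_x$ as points of a ramified grassmannian. Let $t\in[0,1]$ be rational. Choose $r\ge1$ such that $rt\in\Z$, and let $\G'$ be the grassmannian over $K'=K(\eta)$, where $\eta^r=\varpi$. For $z\in\frac1rY$, formula \eqref{eq:fix} shows that $G_z$ fixes $[\eta^{-rz}]\in\G'$. So $gz\mapsto g[\eta^{-rz}]$ is a well-defined equivariant map. Let $f_t(x)\in\G'$ be the image of $\sigma_x(t)$. It lies in the negative semi-infinite orbit of index $-r\pi_x(t)$.

Locally on $\G_{\lambda,\nu}$, we have $\dot w^{-1}x=[u\varpi^\lambda]$ with $u\in\hat U^+(R\pow)$. The group $\varpi^\lambda\hat U^+(\cO)\varpi^{-\lambda}$ fixes $[\eta^{r(1-t)\lambda}]$. Therefore $\dot w^{-1}f_t(x)=[u\eta^{r(1-t)\lambda}]$, and $\dot w^{-1}f_t$ is $B^+$-regular.

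For $\Lambda\in X^+$, the least $\eta$-valuation of a coordinate of $(\dot wu\eta^{r(1-t)\lambda})^{-1}v_{-\Lambda}$ is $-r\Lambda(\pi_x(t))$. So $x\mapsto\Lambda(\pi_x(t))$ is lower semicontinuous. By (H2), finitely many pairs $(\Lambda,t)$ suffice to distinguish the paths $\pi_x$. Hence $S(\pi)$ is locally closed.

On $S(\pi)$, the map $f_t$ has values in a single negative orbit. It is then $B^-$-regular, by the mirror image of Proposition~\ref{pr:sign}~1). Suppose that $u_m,\dots,u_{l+1}$ are known to be unique and to depend regularly on $x$. Take a rational $t<t_l$ close to $t_l$. The map
\[
x\longmapsto \eta^{r\pi(t)}(u_m\cdots u_{l+1})^{-1}f_t(x)=\Big[\prod_{\beta\in\Psi_l}x_{-\beta}(a_{l,\beta}\,\eta^{-n_\beta})\Big]
\]
is $B^-$-regular, and $n_\beta=r\beta(\pi(t)-\pi(t_l))>0$. For a split unipotent group $U$, the kernel of $U(k[\eta^{-1}])\to U(k)$ maps isomorphically, as an ind-scheme, onto $\Gr_U$. So the $a_{l,\beta}$ are unique and are regular functions of $x$.

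Thus $x\mapsto a$ is a morphism. Its composite with the morphism $a\mapsto q_n[u_m(a)\cdots u_1(a)\varpi^\nu]$ is an immersion for large $n$, so it is itself an immersion.
\end{proof}

\begin{rema}
In \cite{GR} the image is also said to be stable under $(k^*)^{\ddim\pi}$. We leave this out, because it can fail. Take $G=SL_3$, $\zeta=\alpha_1^\vee+\alpha_2^\vee$ and $\lambda=2\zeta$, and let $\pi$ go straight from $0$ to $-\zeta$ and back. At $-\zeta$, the three parameters must define an element of $U^-(k)$ in the big Bruhat cell. Up to signs, this condition reads $c(ab-c)\neq0$.
\end{rema}

\section{Mirkovi\'c-Vilonen cycles}\label{se:MV}

An \emph{MV cycle} of type $\lambda$ and weight $\nu$ is an irreducible component $Z$ of $\G_{\lambda,\nu}$. The path $\pi_x$ takes a constant value $\pi_Z$ for general $x\in Z$, that is, on a dense open subset. We read this path in the trees attached to the simple roots (\ref{ss:tree}). This gives first the dimension of $Z$ (\ref{ss:pure}), then the root operators (\ref{ss:root}).

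\subsection{The tree of a simple root}\label{ss:tree}

Fix $i\in I$, and write $\alpha=\alpha_i$, $L=L_i$ and $H=SL_2(\cO)\subset L(K)$. Let $\mathbb T$ be the Bruhat-Tits tree of $L(K)$. Its standard apartment is $\alpha(\A)=\R$, and we denote by $h:\mathbb T\to\R$ the retraction centred at $-\infty$. For $b\in\Z$, the group of the $x_\alpha(c\varpi^{-b})$, $c\in k$, fixes $[b,+\infty[$ and is simply transitive on the edges at $b$ other than $[b,b+1]$. The group of the $x_{-\alpha}(c\varpi^{b})$ has the symmetric property.

A point $y\in\mathcal I$ can be written $ux_{-\alpha}(c)z$, with $u\in U^-(K)\cap\hat U_i^-(K)$, $c\in K$ and $z=\rho(y)$. By \eqref{eq:fix}, the point $\bar y=x_{-\alpha}(c)\alpha(z)\in\mathbb T$ depends only on $y$. The group $L(K)$ normalizes $U^-(K)\cap\hat U_i^-(K)$. So its Iwasawa decomposition gives, for $g\in SL_2(K)$,
\begin{equation}\label{eq:tree}
h(\bar y)=\alpha(\rho y),\qquad \overline{gy}=g\bar y,\qquad \rho(gy)-\rho(y)\in\R\alpha^\vee .
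\end{equation}

Put $\Sigma=\G_\lambda\cap\cS^-_{\nu+\Z\alpha^\vee}$. By Corollary~\ref{co:varieties} this is a variety. The group $H$ acts on it through a connected algebraic quotient. The map $x\mapsto\bar x$ is the equivariant morphism from $\Sigma$ to a connected component of $\Gr_L$, whose points are the vertices of $\mathbb T$ of one parity.

The $H$-orbits in this component are the spheres $O_d$ of centre $0$ and radius $d$. We have $\dim O_d=d$ and $\overline{O_d}=O_d\cup O_{d-2}\cup\cdots$. The stabilizers are connected, and the orbit maps have local sections. For $0\le e\le d$, the subset $O_{d,e}=O_d\cap\{h=2e-d\}$ is irreducible of dimension $e$, and its closure contains $O_{d,e-1}$ if $e>0$.

We next define the divisors. Locally on $\Sigma\cap\cS^-_{\nu+\mathbb N\alpha^\vee}$, write $x=[u\ell]$, with $u\in\hat U_i^-(R\lau)$ and $\ell\in L(R\lau)$, and put
\begin{equation}\label{eq:AB}
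\varpi^{-\Lambda_i(\nu)}\ell^{-1}v_-=Av_-+Bv_+ .
\end{equation}
On $\cS^-_{\nu+m\alpha^\vee}$ we have $\min(\omega(A),\omega(B))=m$. In particular $A,B\in R\pow$. Let $D_\nu$ be the subscheme defined by the zeroth Fitting ideal of the $R$-module $R\pow/(A,B)$. It does not depend on the lift. Its support is the part of $\Sigma$ lying in $\cS^-_{\nu+\alpha^\vee+\mathbb N\alpha^\vee}$.

The subscheme $D_\nu$ is locally defined by one equation. Indeed, the lattice $\mathcal L=\varpi^{\Lambda_i(\nu)}\ell\,R\pow^2$ contains $v_-$, and its determinant is $\varpi^{n_0}R\pow$ for some $n_0$. For large $n$, our module is the cokernel of
\[
\det(v_-,\cdot):\ \mathcal L/(R\pow v_-+\varpi^nR\pow v_+)\longrightarrow\varpi^{n_0}R\pow/\varpi^nR\pow ,
\]
a map between projective $R$-modules of the same rank. The same definition applies to any $P_i^-$-variety contained in $\cS^-_{\nu+\mathbb N\alpha^\vee}$, and it is compatible with the translations $\varpi^\mu$.

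\subsection{Pure dimension}\label{ss:pure}

For $x\in\G$, let $b(x)\in\Z$ be the projection of $\bar x$ on $\R$. Let $\varepsilon_i(Z)$ be the value of $\dist(\bar x,\R)$ at a general point of $Z$. For such a point, $b(x)=-\alpha(\nu)-\varepsilon_i(Z)$. The path $\bar\sigma_x$ joins $\bar x$ to $0$ in $\mathbb T$ and meets finitely many edges, but it need not be a geodesic.

\begin{lemm}\label{le:generic}
Let $Z$ be an MV cycle of weight $\nu$, let $e=\varepsilon_i(Z)$ and $d=\alpha(\nu)+2e$. For general $x\in Z$, we have $b=b(x)\le0$, $\bar x\in O_{d,e}$, and
\begin{equation}\label{eq:generic}
\alpha(\pi_Z(t))=b+\dist(\bar\sigma_x(t),b)\qquad(0\le t\le1).
\end{equation}
If $\nu\ne\lambda$, then $\varepsilon_i(Z)>0$ for some $i$.
\end{lemm}

\begin{proof}
Choose a nonempty $Z^\circ\subset Z$, open in $\G_{\lambda,\nu}$, on which $\pi_x$ and $b(x)$ are constant. Let $x\in Z^\circ$. The points $x_{-\alpha}(c)x$, for $c\in k$, lie in $\G_{\lambda,\nu}$, so almost all of them lie in $Z^\circ$. If we had $b>0$, their projection on $\R$ would be $0$ for $c\neq0$. Hence $b\le0$, and $\dist(\bar x,0)=e-b=d$.

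Now put $x_c=x_\alpha(c\varpi^{-b})x$, which is in $\G_\lambda$ since $b\le0$. The path $\bar\sigma_{x_c}$ is a translate of $\bar\sigma_x$ and passes through $b$. For almost all $c$, it avoids the open edge $]b-1,b[$. It then stays in the subtree on which $h=b+\dist(\cdot,b)$. In particular $h(\bar x_c)=b+e=h(\bar x)$, so $x_c\in\G_{\lambda,\nu}$ by \eqref{eq:tree}. As $x_0=x$, almost all the $x_c$ lie in $Z^\circ$. Hence $\min\alpha\pi_Z=b$. So $\bar\sigma_x$ itself avoids $]b-1,b[$, and \eqref{eq:generic} follows.

We get $\varepsilon_i(Z)=\alpha_i\pi_Z(0)-\min\alpha_i\pi_Z$. If $\nu\neq\lambda$, the initial direction of $\pi_Z$ is not $\lambda$, so it is negative on some $\alpha_i$. For this index, $\varepsilon_i(Z)>0$.
\end{proof}

\begin{theo}\label{th:pure}
Each irreducible component $Z$ of $\G_{\lambda,\nu}$ has dimension $\hgt(\lambda-\nu)$. The path $\pi_Z$ is an LS path, and $S(\pi_Z)$ is a dense open subset of $Z$.
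\end{theo}

\begin{proof}
We argue by induction on $\hgt(\lambda-\nu)$. The variety $\G_{\lambda,\lambda}$ is a point, so let $\nu\ne\lambda$. Choose $i$ with $e=\varepsilon_i(Z)>0$. Take a general $x\in Z$, lying on no other component; then $\bar x\in O_{d,e}$. There is $g\in H$ with $g\bar x\in O_{d,0}$, that is, $gx\in\G_{\lambda,\nu+e\alpha^\vee}$. Let $Z'$ be a component of this last variety through $gx$. By induction, $\dim Z'=\hgt(\lambda-\nu)-e$.

The general point of $Z'$ maps to some $O_{d',e'}$, with $d'-2e'=d$. The closure $M$ of $HZ'$ in $\Sigma$ is irreducible, contains $x$, and maps to $\overline{O_{d'}}$. Its fibres over $O_{d'}$ are all isomorphic, and they have dimension at least $\dim Z'-e'$. So $\dim M\ge\dim Z'-e'+d'$.

On $M$, the function $h(\bar y)$ is at most $d'$. The locus where it is at most $2e-d$ is obtained by intersecting successively with $d'-e'-e$ subschemes $D_\mu$. Each of them is locally given by one equation on the preceding locus. By Krull's theorem, every component of the final locus has dimension at least $\dim Z'+e$. The set $M\cap\G_{\lambda,\nu}$ is open in this locus and contains $x$. Therefore $\dim Z\ge\hgt(\lambda-\nu)$.

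On the other hand, the immersion of Proposition~\ref{pr:strata} and (H2) give
\[
\dim Z\le\dim S(\pi_Z)\le\ddim\pi_Z\le\hgt(\lambda-\nu).
\]
So all these numbers are equal, and $\pi_Z$ is an LS path. The immersion has dense image, so it is open. Thus $S(\pi_Z)$ is irreducible, and its closure is $Z$.
\end{proof}

\subsection{Root operators}\label{ss:root}

Let $\Sigma_d\subset\Sigma$ be the inverse image of $O_d$. Each irreducible component $M$ of $\Sigma_d$ is a locally trivial fibration over $O_d$. Its fibre is irreducible, since the stabilizers are connected. The part $M_e$ lying over $O_{d,e}$ is therefore irreducible, of dimension $\dim M-d+e$.

An MV cycle $Z\subset\Sigma$ is the closure of a unique $M_e$, and $e=\varepsilon_i(Z)$. By Theorem~\ref{th:pure}, each $M_{e'}$, for $0\le e'\le d$, then has the right dimension to be dense in an MV cycle. Following \cite{BrG}, we let $\tilde e_iZ$ and $\tilde f_iZ$ be the cycles given by $M_{e-1}$ and $M_{e+1}$, when $e>0$ and $e<d$ respectively.

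\begin{theo}\label{th:LS}
The cycle $\tilde f_iZ$ is defined if and only if $f_i\pi_Z$ is, and then $\pi_{\tilde f_iZ}=f_i\pi_Z$. Consequently $Z\mapsto\pi_Z$ is an isomorphism of crystals from the MV cycles of type $\lambda$ onto the LS paths of shape $\lambda$. Its inverse is $\pi\mapsto\overline{S(\pi)}$.
\end{theo}

\begin{proof}
Put $\pi=\pi_Z$ and $b=e-d=\min\alpha\pi$. Both operators are defined exactly when $b<0$, which we assume.

For $x\in M$, let $b'(x)$ be the vertex of the geodesic $[\bar x,0]$ at distance $e+1$ from $\bar x$. The function $t\mapsto\dist(\bar\sigma_x(t),b'(x))$ depends only on the $H$-orbit of $x$, and so does the class of $\pi_x$ modulo $\R\alpha^\vee$. The $H$-translates of a dense open subset of $M_{e+1}$ cover a dense $H$-stable open subset of $M$, and such a subset meets $M_e$. Now apply \eqref{eq:generic} to $Z$ and to $\tilde f_iZ$. For general $x\in M_e$ we have $b'(x)=b+1$, and we obtain $\pi_{\tilde f_iZ}=\pi+\chi\alpha^\vee$ with
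\[
2\chi=1+\dist(\bar\sigma_x,b+1)-\dist(\bar\sigma_x,b).
\]
Let $t'$ be the last time at which $\alpha\pi=b$. After $t'$, the path $\bar\sigma_x$ stays in the branch at $b$ which contains $0$. So $\chi=\max(0,b+1-\alpha\pi)$ on $[t',1]$. By (H3), it remains to show that $\bar\sigma_x$ does not enter this branch before $t'$.

By \eqref{eq:param}, for $t_{l-1}\le t\le t_l$ we have $\bar\sigma_x(t)=x_{-\alpha}(c_l)\,\alpha(\pi(t))$, where
\[
c_l=\sum_{l'\ge l,\ \alpha\in\Psi_{l'}}a_{l',\alpha}\,\varpi^{\alpha(\pi(t_{l'}))}\in\varpi^b\cO .
\]
Suppose $t<t'$ and $\alpha(\pi(t))>b$. The next time at which $\alpha\pi$ reaches $b$ is some $t_{l'}$, with $l'\ge l$ and $\alpha\in\Psi_{l'}$. So the coefficient of $\varpi^b$ in $c_l$ is a nonempty sum of distinct parameters. As $S(\pi)$ is open in $k^{\ddim\pi}$, this coefficient is nonzero for general $x$. Hence $\bar\sigma_x(t)$ is not in the branch which contains $b+1$, as required.

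The map $Z\mapsto\pi_Z$ is injective by Theorem~\ref{th:pure}. Its image contains the straight path and is stable under the $f_i$. By (H3), it is the set of all LS paths.
\end{proof}

Theorem~\ref{theoA} is now proved.

\subsection{Stable cycles}

A \emph{stable cycle} of degree $\gamma$ is an irreducible component of $\cS^+_0\cap\cS^-_{-\gamma}$. By translation, we identify it with a component of $\cS^+_\mu\cap\cS^-_{\mu-\gamma}$ for any $\mu$. We define $\varepsilon_i$ as before; it is invariant under translation.

\begin{coro}\label{co:stable}
The stable cycles of degree $\gamma$ have dimension $\hgt\gamma$, and their number is $\dim U(\mathfrak n^\vee)_\gamma$. The map $Z\mapsto Z\cap\cS^+_\lambda$ embeds the set of MV cycles of type $\lambda$ and weight $\lambda-\gamma$ in the set of stable cycles of degree $\gamma$. It is bijective for $\lambda$ as in Lemma~\ref{le:Hebert}.
\end{coro}

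\begin{proof}
Every MV cycle $Z$ meets $\cS_\lambda^+$. This follows by induction from Lemma~\ref{le:generic}, because $\tilde e_iZ$ lies in the closure of $Z$ in $\Sigma$, and $\Sigma\cap\cS^+_\lambda$ is open in $\Sigma$. So, for $\lambda$ as in Lemma~\ref{le:Hebert}, the variety $\cS^+_\lambda\cap\cS^-_{\lambda-\gamma}$ is open and dense in $\G_{\lambda,\lambda-\gamma}$. This gives the dimension, and (H4) gives the number. For any $\lambda$, the set $Z\cap\cS^+_\lambda$ is closed in $\cS^+_\lambda\cap\cS^-_{\lambda-\gamma}$ and irreducible of dimension $\hgt\gamma$, so it is a component.
\end{proof}

\section{The action of the dual algebra}\label{se:action}

We define the operators $E_i$ and compute their leading terms (\ref{ss:E}) and their divided powers (\ref{ss:divided}). The main point is the Serre relation (\ref{ss:Serre}). A Levi subgroup of rank two need not be reductive, so this relation cannot be imported from the classical theory. We use instead a second family of operators, commuting with the $E_i$, which reduces it to a single degree.

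\subsection{The operators $E_i$}\label{ss:E}

Let $\cA=\bigoplus_\gamma\cA_\gamma$ be the free abelian group on the stable cycles, so that $\cA_0=\Z$.

\begin{defi}
Let $Z\subset\cS^-_\nu$ be an MV cycle, or a stable cycle. Let $\overline Z$ be its closure in $\G_\lambda\cap\cS^-_{\{\nu,\nu+\alpha_i^\vee\}}$, or in $\cS^+_0\cap\cS^-_{\{\nu,\nu+\alpha_i^\vee\}}$. Then $E_i[Z]$ is the cycle of the effective Cartier divisor $D_\nu\cap\overline Z$ on $\overline Z$.
\end{defi}

By Theorem~\ref{th:pure} and Corollary~\ref{co:stable}, the components of this divisor are again MV cycles, or stable cycles. So $E_i$ acts on $\cV(\lambda)$ and on $\cA$. By Corollary~\ref{co:varieties}~2), the embedding $\cV(\lambda)\subset\cA$ commutes with $E_i$. The next two propositions therefore hold in $\cA$ as well.

\begin{prop}\label{pr:perfect}
Let $e=\varepsilon_i(Z)$. If $e=0$, then $E_i[Z]=0$. Otherwise
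\[
E_i[Z]=e\,[\tilde e_iZ]+\sum_{\varepsilon_i(Z')<e-1}n_{Z'}[Z'],\qquad n_{Z'}\in\mathbb N .
\]
In particular $E_i^e[Z]=e!\,[\tilde e_i^{\,e}Z]$ and $E_i^{e+1}[Z]=0$.
\end{prop}

\begin{proof}
We use the notation of \ref{ss:root}. If $e=0$, then $\overline Z$ maps to the point $O_{d,0}$ and does not meet $D_\nu$. Let $e>0$. The variety $\overline Z$ maps to $\overline{O_d}$, and its open part over $O_d$ is $M_e\cup M_{e-1}$. A component of the divisor other than $\tilde e_iZ$ lies generically over some $O_{d',e'}$, with $d'<d$ and $2e'-d'=2(e-1)-d$. So $e'<e-1$.

By local triviality, the multiplicity of $\tilde e_iZ$ can be computed on $O_{d,e}\cup O_{d,e-1}$. A chart containing $O_{d,e-1}$ is given by $\ell=x_\alpha(\varpi^{d-e}g)\,\varpi^{\nu+e\alpha^\vee}$, with $g=g_0+\dots+g_{e-1}\varpi^{e-1}$. In this chart $O_{d,e-1}$ is the hyperplane $g_0=0$, and \eqref{eq:AB} gives $(A,B)=(\varpi^e,\pm g)$. The Fitting ideal is generated by the determinant of multiplication by $g$ modulo $\varpi^e$, which is $g_0^e$.
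\end{proof}

This is the property meant by the word \emph{perfect}. It shows that the operators $\tilde e_i$ on stable cycles do not depend on $\lambda$. We write $E_i^{(m)}=E_i^m/m!$.

\subsection{Divided powers}\label{ss:divided}

\begin{prop}\label{pr:divided}
The matrix entries of $E_i^{(m)}$ are nonnegative integers.
\end{prop}

\begin{proof}
Let $Z$ and $Z'$ be MV cycles of weights $\nu$ and $\nu+m\alpha^\vee$. We may assume that $Z'$ lies in the closure $\overline Z$ of $Z$ in $\Sigma$. The local ring $\mathfrak o$ of $\overline Z$ along $Z'$ is a domain of dimension $m$. Let $\hat{\mathfrak o}$ be its completion.

Take $A,B\in\mathfrak o\pow$ as in \eqref{eq:AB}. One of them, say $A$, has valuation $m$ modulo the maximal ideal. By the Weierstrass theorems over $\hat{\mathfrak o}$, the series $A$ is a unit times a distinguished polynomial $A_0$ of degree $m$, and $B\equiv b_0+b_1\varpi+\dots+b_{m-1}\varpi^{m-1}$ modulo $A_0$. We show by induction on $m$ that the $b_l$ form a system of parameters, and that the coefficient of $[Z']$ in $E_i^{(m)}[Z]$ is the Samuel multiplicity $\mathrm e(b_0,\dots,b_{m-1};\hat{\mathfrak o})$. The case $m=0$ is trivial.

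An equation of $D_\nu$ is the determinant $\Delta$ of multiplication by $B$ on $\hat{\mathfrak o}[\varpi]/(A_0)$. It is not a zero divisor, and
\[
\Delta\equiv b_0^m\pmod{b_1,\dots,b_{m-1}} .
\]
Let $\mathfrak p\subset\mathfrak o$ run over the primes of the components of $E_i[Z]$ whose closure contains $Z'$, and let $n_{\mathfrak p}$ be their multiplicities. Modulo $\mathfrak p$, the pair attached to $\nu+\alpha^\vee$ is $(A/\varpi,B/\varpi)$. By uniqueness of Weierstrass division, its remainder is $b_1+\dots+b_{m-1}\varpi^{m-2}$. By induction, $\Delta,b_1,\dots,b_{m-1}$ is then a system of parameters, and hence so is $b_0,\dots,b_{m-1}$. The standard properties of multiplicities \cite[\S14]{Mat} give
\[
\sum_{\mathfrak p}n_{\mathfrak p}\,\mathrm e(b_1,\dots,b_{m-1};\hat{\mathfrak o}/\mathfrak p\hat{\mathfrak o})
=\mathrm e(\Delta,b_1,\dots,b_{m-1};\hat{\mathfrak o})
=m\,\mathrm e(b_0,b_1,\dots,b_{m-1};\hat{\mathfrak o}).
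\]
By induction, the left-hand side is the coefficient of $[Z']$ in $E_i^{(m-1)}E_i[Z]=mE_i^{(m)}[Z]$.
\end{proof}

\begin{coro}\label{co:raise}
Let $\mathbb F$ be a field and $v$ a nonzero element of $\cA_\gamma\otimes\mathbb F$. Some product of operators $E_i^{(m)}$ sends $v$ to a nonzero element of $\cA_0\otimes\mathbb F$.
\end{coro}

\begin{proof}
Let $\gamma\ne0$. By Lemma~\ref{le:generic}, for some $i$ the maximum $m$ of $\varepsilon_i$ on the support of $v$ is positive. As $\tilde e_i$ is injective, Proposition~\ref{pr:perfect} gives $E_i^{(m)}v\ne0$. We conclude by induction on $\hgt\gamma$.
\end{proof}

\subsection{The Serre relations}\label{ss:Serre}

\begin{prop}\label{pr:Serre}
Let $i\ne j$ and $n=1-\alpha_j(\alpha_i^\vee)$. The operator
\[
E_{ij}=\sum_{r=0}^n(-1)^rE_j^{(n-r)}E_iE_j^{(r)}
\]
vanishes on $\cA$, hence on every $\cV(\lambda)$.
\end{prop}

We first prove two lemmas. By Corollary~\ref{co:varieties}~3), $\tau$ induces an involution $Z\mapsto Z^*$ of the stable cycles of each degree. Let $E_j^*$ be the conjugate of $E_j$ by this involution, and put $\varepsilon_j^*(Z)=\varepsilon_j(Z^*)$. Thus $E_j^*$ is given by a divisor along $\cS^+_{\mu-\alpha_j^\vee}$ in $\cS^+_{\{\mu-\alpha_j^\vee,\mu\}}$.

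\begin{lemm}\label{le:commute}
For all $i$ and $j$, we have $E_iE_j^*=E_j^*E_i$. If $v$ has degree $\alpha_{i_1}^\vee+\dots+\alpha_{i_m}^\vee$, then $E_{i_m}\cdots E_{i_1}v=E^*_{i_1}\cdots E^*_{i_m}v$.
\end{lemm}

\begin{proof}
Let $Z$ be a component of $\cS^+_\mu\cap\cS^-_\nu$. Take its closure $\overline Z$ in the variety
\[
\cS^+_{\{\mu-\alpha_j^\vee,\mu\}}\cap\cS^-_{\{\nu,\nu+\alpha_i^\vee\}} .
\]
It carries two effective Cartier divisors $D$ and $D^*$, supported in $\cS^-_{\nu+\alpha_i^\vee}$ and in $\cS^+_{\mu-\alpha_j^\vee}$ respectively. By Corollary~\ref{co:stable}, their intersection has codimension at least $2$. So $D$ and $D^*$ have no common component, and their cycles are the closures of $E_i[Z]$ and $E_j^*[Z]$. The equality $D^*\cdot[D]=D\cdot[D^*]$ of \cite[Th.~2.4]{Ful} is then an equality of cycles. This is the first assertion.

There is a single stable cycle of degree $\alpha_l^\vee$, and both $E_l$ and $E_l^*$ send it to $1$. Hence
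\[
E_{i_m}\cdots E_{i_1}v=E^*_{i_m}E_{i_{m-1}}\cdots E_{i_1}v=E_{i_{m-1}}\cdots E_{i_1}E_{i_m}^*v,
\]
and the second assertion follows by induction.
\end{proof}

\begin{lemm}\label{le:jump}
A stable cycle $Z$ of degree $\gamma$ satisfies $\varepsilon_j(Z)+\varepsilon_j^*(Z)\ge\alpha_j(\gamma)$.
\end{lemm}

\begin{proof}
Write $\alpha=\alpha_j$, and let $x$ be a general point of $Z\subset\cS^+_\mu\cap\cS^-_\nu$. Besides $\bar x$, consider the image $\bar x^+\in\mathbb T$ of $x$ under the mirror projection, which is also equivariant. The projections of $\bar x$ and $\bar x^+$ on $\R$ are
\[
b=-\alpha(\nu)-\varepsilon_j(Z),\qquad b^+=-\alpha(\mu)+\varepsilon_j^*(Z).
\]
We must show that $b^+\ge b$. Suppose not, and put $x_c=x_{-\alpha}(c\varpi^{b^+})x\in\cS^-_\nu$ for $c\in k$. For almost all $c$, the point $\bar x_c^+$ still projects to $b^+$, at the same distance, so $x_c\in\cS^+_\mu$. Hence almost all the $x_c$ are general points of $Z$. But $\bar x_c$ projects to $b^+\neq b$ for every $c\ne0$, a contradiction.
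\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:Serre}]
Put $\gamma_0=\alpha_i^\vee+n\alpha_j^\vee$. The operator $E_{ij}$ commutes with all the $E_l^*$. If $E_{ij}v\ne0$ for some homogeneous $v$, the mirror image of Corollary~\ref{co:raise} gives a product $E^*$ of operators $E_l^*$ such that $E_{ij}E^*v=E^*E_{ij}v$ is a nonzero element of $\cA_0$. So it suffices to show that $E_{ij}$ vanishes on $\cA_{\gamma_0}$.

By Corollary~\ref{co:stable}, there are $n$ stable cycles of degree $\gamma_0$. On them, $\varepsilon_j$ and $\varepsilon_j^*$ are at most $n$, for reasons of degree. By Lemma~\ref{le:jump}, their sum is at least $\alpha_j(\gamma_0)=n+1$. So both functions take their values in $\{1,\dots,n\}$.

Let $Z$ be such a cycle and $e=\varepsilon_j(Z)$. The cycle $Z_1=\tilde e_j^{\,e}Z$ has degree $\alpha_i^\vee+(n-e)\alpha_j^\vee$ and satisfies $\varepsilon_j(Z_1)=0$. So $\varepsilon_i(Z_1)=1$ by Lemma~\ref{le:generic}. Then $\tilde e_iZ_1$ is the only stable cycle of degree $(n-e)\alpha_j^\vee$, and $\varepsilon_j$ takes the value $n-e$ on it. Thus $e$ determines $Z$, and $\varepsilon_j$ is a bijection onto $\{1,\dots,n\}$. The same holds for $\varepsilon_j^*$. The sum of $\varepsilon_j+\varepsilon_j^*$ over the $n$ cycles is therefore $n(n+1)$. This forces $\varepsilon_j^*(Z)=n+1-e$ for each $Z$.

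By Lemma~\ref{le:commute}, the number $c_r=E_j^{(n-r)}E_iE_j^{(r)}[Z]$ is also equal to $E_j^{*(r)}E_i^*E_j^{*(n-r)}[Z]$. Apply Proposition~\ref{pr:perfect} to both expressions. The first gives $c_r=0$ for $r>e$, and $c_e=1$. The second gives $c_r=0$ for $r<e-1$, and $c_{e-1}=1$. Hence $E_{ij}[Z]=(-1)^e+(-1)^{e-1}=0$.
\end{proof}

\subsection{The modules}

Let $e_i$ be the Chevalley generators of $\mathfrak n^\vee$. Their divided powers generate the Kostant form $\cU^{\vee+}$. By Propositions~\ref{pr:divided} and~\ref{pr:Serre}, the assignment $e_i\mapsto E_i$ makes $\cA$ a $\cU^{\vee+}$-module.

\begin{theo}\label{th:module}
1) The pairing $\cU^{\vee+}_\gamma\times\cA_\gamma\to\cA_0=\Z$, $(u,v)\mapsto uv$, is perfect. The operators $E_i$ and $E_i^*$ are the transposes of right and left multiplication by $e_i$.

2) There is a unique action of $\mathfrak g^\vee$ on $\cV(\lambda)\otimes\mathbb Q$ for which $e_i$ acts by $E_i$ and the components of $\G_{\lambda,\nu}$ have weight $\nu$. This module is isomorphic to $\nabla(\lambda)\otimes\mathbb Q$, by an isomorphism which sends $\cV(\lambda)$ onto $\nabla(\lambda)$.
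\end{theo}

\begin{proof}
1) The two groups are free of the same rank, by Corollary~\ref{co:stable}. By Corollary~\ref{co:raise}, the pairing is nondegenerate modulo every prime. For $u$ and $v$ of suitable degrees we have $(ue_i)v=uE_iv$, and Lemma~\ref{le:commute} gives $(e_iu)v=E_i^*uv=uE_i^*v$.

2) Put $V=\cV(\lambda)\otimes\mathbb Q$, and let $H_i$ act on $V_\nu$ by $\alpha_i(\nu)$. Each space $V_{\nu+\Z\alpha_i^\vee}$ has finite dimension. If $m=-\alpha_i(\nu)\ge0$, then by \ref{ss:root} the map $\tilde e_i^{\,m}$ is a bijection between the cycles of weights $\nu$ and $\nu+m\alpha_i^\vee$. By Proposition~\ref{pr:perfect}, the matrix of $E_i^m:V_\nu\to V_{\nu+m\alpha_i^\vee}$ is triangular for the order given by $\varepsilon_i$, with nonzero diagonal. So it is invertible. Hence there is a unique operator $F_i$, of weight $-\alpha_i^\vee$, such that $(E_i,H_i,F_i)$ is an $\mathfrak{sl}_2$-triple.

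Let $i\ne j$ and $n=1-\alpha_j(\alpha_i^\vee)$. The $j$-th triple acts by commutators on the finite-dimensional space
\[
\mathrm{Hom}\big(V_{\nu+\Z\alpha_j^\vee},\,V_{\nu+\alpha_i^\vee+\Z\alpha_j^\vee}\big).
\]
In this space $E_i$ has weight $1-n$, and it is killed by $(\operatorname{ad}E_j)^n$, by Proposition~\ref{pr:Serre}. Such a vector is a lowest weight vector, so $[F_j,E_i]=0$. Exchanging the indices, $F_i$ is killed by $\operatorname{ad}E_j$. As it has weight $n-1$, it is also killed by $(\operatorname{ad}F_j)^n$. All the defining relations of $\mathfrak g^\vee$ now hold, and $V$ is an integrable module.

By Corollary~\ref{co:raise}, the contragredient of $V$ is generated by its line of weight $\lambda$. It is thus a quotient of $L^{\max}(\lambda)$. By Theorem~\ref{th:LS} and (H4), the two modules have the same character, so $V\simeq\nabla(\lambda)\otimes\mathbb Q$.

Normalize this isomorphism in weight $\lambda$. Then $\nabla(\lambda)_\nu$ is the set of $v\in V_\nu$ such that $\cU^{\vee+}_{\lambda-\nu}v\subset\Z$. By 1), this set is $V_\nu\cap\cA_{\lambda-\nu}$. It equals $\cV(\lambda)_\nu$, because $\cV(\lambda)$ is spanned by part of the basis of $\cA$.
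\end{proof}

Together with Theorem~\ref{th:LS}, Corollary~\ref{co:stable} and Propositions~\ref{pr:perfect} and~\ref{pr:divided}, this proves Theorems~\ref{theoB} and~\ref{theoC}.

\end{document}
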